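\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\SK}{C_{\mathsf{SK}}}
\newcommand{\PD}{C_{\mathsf{PD}}}
\newcommand{\KA}{K_{\mathsf A}}
\newcommand{\KB}{K_{\mathsf B}}

\begin{document}
\title{The Two-Party Secrecy Capacity with Public Discussion Is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
One auxiliary random variable describes the secrecy capacity of the wiretap channel (WTC). Two describe the cost-constrained WTC, and also key agreement with one-way public communication. We show that no finite number suffices once both legitimate parties may speak in public. The two-party secret-key capacity of a finite memoryless source, whose characterization has been open since 1993, cannot be approximated by an algorithm to within any additive constant. The same holds for the secrecy capacity of a discrete memoryless WTC with public discussion. More strongly, every effective method of proving upper bounds misses the capacity of some source by an arbitrarily large amount. The results persist if each party sends a single message and secrecy is perfect. The proof constructs sources for which every nearly optimal protocol determines a finite graph with prescribed local structure, and then applies the undecidability theorem behind the refutation of the Aldous--Lyons conjecture.
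\end{abstract}

\section{Introduction}

Information-theoretic security asks how much secrecy two parties can extract from noise. For Wyner's wiretap channel (WTC) \cite{Wyner}, the answer is a maximum over one auxiliary random variable \cite{CK}. Sreekumar, Bunin, Goldfeld, Permuter and Shamai \cite{SBGPS} showed that an input cost constraint changes the answer to
\begin{equation}\label{eq:two}
\max_{U-V-X-(Y,Z):\ \EE[\mathsf C(X)]\le b}\ I(V;Y|U)-I(V;Z|U),
\end{equation}
and that the second auxiliary cannot be dropped. With the law of $X$ fixed, the same expression is the secret-key capacity of a source when only the holder of $X$ may send public messages \cite{AC}. A small change in the model can thus raise the number of auxiliaries, and one may ask how far this goes.

The basic unresolved case is the one in which both parties may speak in public. Maurer \cite{Maurer} and Ahlswede and Csisz\'ar \cite{AC} introduced it in 1993, in a source version and a channel version. Finding its capacity has been a central problem of the field ever since. We prove that this capacity has no computable description. No number of auxiliaries of computable cardinality gives it, even to within a constant number of bits.

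\subsection{Background}

Two-way discussion can produce a key when one-way communication cannot \cite{Maurer}. The capacity is known in special cases, such as when the three observations form a Markov chain \cite{Maurer,AC}. It is known for any number of parties if the eavesdropper has no observation of her own \cite{CN}. For general sources there is a sequence of upper bounds: the conditional mutual information $I(X;Y|Z)$, the intrinsic information \cite{MW}, the reduced intrinsic information \cite{RW}, and the bounds of Gohari and Anantharam \cite{GA}. The last work also gives an interactive lower bound, and \cite{GGK} gives a multi-letter criterion for positive capacity. To our knowledge, it was open whether the two-party capacity is computable.

Earlier undecidability results in information theory concern other questions. Those of \cite{EP,BSP} use channels with memory, and \cite{BMZ} treats a restricted entanglement-assisted zero-error capacity of quantum channels. The results on network coding \cite{Li} and on entropic and almost entropic representability \cite{KY,Yashfe} concern exact feasibility, and do not rule out numerical approximation.

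Our source of hardness is a theorem of Bowen, Chapman, Lubotzky and Vidick \cite{BCLV,BCV}, which builds on $\mathsf{MIP}^*=\mathsf{RE}$ \cite{MIP}. It encodes the halting problem in the existence of finite labeled graphs that pass a local test at nearly every vertex. This is the only deep result that we use without proof.

\subsection{Contributions}

We show that the secret-key capacity of finite memoryless sources cannot be approximated from above by any algorithm, and we transfer this to the WTC with public discussion. Since one public message leads to \eqref{eq:two}, the boundary is sharp: the capacity is computable with one message and uncomputable with two.

In our sources, Alice holds vectors $a$, Bob holds vectors $b$, and the two hold additive shares of bilinear functions $\beta(a,b)$. Two such correlations can be merged by announcing the differences of their vectors. This releases half of their mutual information as key. The eavesdropper's observation penalizes any announcement that says something about certain windows of coordinates. A merging strategy must therefore choose a large matching in which prescribed paths close into short cycles, which is an undecidable problem.

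The main work is to show that arbitrary interactive protocols cannot avoid this problem. A hashing argument first reduces every protocol to an entropy optimization. A rigidity theorem then extracts a matching from any nearly optimal solution, with no assumption of linearity.

Several ingredients are adapted from elsewhere. Matched linear messages go back to K\"orner and Marton \cite{KM}, and shifting a bilinear correlation by public differences is Beaver's technique \cite{Beaver}. The collision count in our converse follows \cite{ADT}. Lemma~\ref{lem:bil} is an entropy form of the K\H{o}v\'ari--S\'os--Tur\'an argument \cite{KST}. The rigidity proof uses a closure operation similar to density restoration \cite{GLMWZ}, a splitting argument resembling Kneser's theorem for products of codes \cite{MZ}, and the linearity and singleton tests of \cite{BLR,BCHKS,PRS}.

\subsection{Organization}

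Section~\ref{sec:setup} defines the two capacities. Section~\ref{sec:main} states the results and constructs the sources. Section~\ref{sec:proofs} contains the proofs, with two lemmas deferred to the appendices. Section~\ref{sec:end} discusses what remains open.

\section{Preliminaries and Problem Setup}\label{sec:setup}

\subsection{Notation}

All random variables take finitely many values, and logarithms are to base $2$. We write $[s]=\{1,\dots,s\}$, $\F_Q$ for the field with $Q$ elements, and $\triangle$ for symmetric difference. A source or channel is \emph{rational} if its probabilities are rational, and it is then given to an algorithm as a table. A set is \emph{recursively enumerable} (r.e.) if some algorithm lists exactly its elements. The set of Turing machines that do not halt is not r.e.

\subsection{Problem Setup}

A source is a probability mass function (PMF) $P=P_{X,Y,Z}$ on a product of three finite sets.

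\begin{definition}[\textbf{Protocol}]
In an $L$-letter protocol, Alice, Bob and Eve observe $X^L$, $Y^L$ and $Z^L$, drawn i.i.d.\ from $P$. Alice and Bob also have independent local randomness. They take turns sending public messages, each a function of the sender's observation, the sender's local randomness and the earlier messages. The transcript is denoted by $F$. Finally, Alice and Bob compute keys $\KA,\KB\in\mathcal K$ from what they have seen.
\end{definition}

\begin{definition}[\textbf{Achievability}]
A rate $R$ is achievable if, for every $\epsilon>0$ and all large $L$, some $L$-letter protocol satisfies
\begin{equation}\label{eq:ach}
\log|\mathcal K|\ge L(R-\epsilon),\qquad \PP(\KA\ne\KB)\le\epsilon,\qquad \log|\mathcal K|-H(\KA|F,Z^L)\le\epsilon L .
\end{equation}
\end{definition}

\begin{definition}[\textbf{Capacities}]
The secret-key capacity $\SK(P)$ is the supremum of the achievable rates. The secrecy capacity with public discussion $\PD(W)$ of a WTC $W=P_{Y,Z|X}$ is defined in the same way, except that Alice chooses each channel input from her local randomness and the messages so far. Discussion is allowed between channel uses.
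\end{definition}

By the one-time pad, $\PD(W)$ is also the largest rate of confidential messages. We impose no cost constraint. Since this is the case $\mathsf C\equiv0$, our negative results also apply to the class of cost-constrained channels.

\section{Main Results}\label{sec:main}

We first state the uncomputability theorem and its consequences. We then describe the sources that prove it.

\subsection{Uncomputability}

\begin{theorem}[\textbf{No effective converse}]\label{thm:main}
Let $\Delta\ge0$. Let $\mathcal S$ be an r.e.\ set of pairs $(P,R)$, each consisting of a rational source and a rational number with $\SK(P)\le R$. Then there is a rational source $P$ such that
\[
R>\SK(P)+\Delta\qquad\text{whenever }(P,R)\in\mathcal S .
\]
The same holds for rational WTCs, with $\PD$ in place of $\SK$.
\end{theorem}

The proof is in Section~\ref{sec:pfmain}. By a \emph{finite-letter formula} we mean an expression built from the entropies of finitely many source or channel letters and finitely many auxiliaries. It may use rational linear combinations, finite maxima and minima, and nested maxima and minima over the PMFs and conditional PMFs that generate the variables. The expression and the cardinalities of the auxiliaries must be computable from the alphabet sizes.

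\begin{cor}[\textbf{No number of auxiliaries suffices}]\label{cor:main}
For every $\Delta\ge0$, the following hold for $\SK$, and likewise for $\PD$.
\begin{enumerate}
\item No algorithm approximates $\SK(P)$ to within $\Delta$ for all rational $P$.
\item No finite-letter formula is within $\Delta$ of $\SK(P)$ for all $P$.
\item For every sound r.e.\ axiom system, there are rational $P$ and $R$ such that $\SK(P)\le R-\Delta$, but the statement $\SK(P)\le R$ has no proof in the system.
\end{enumerate}
\end{cor}

\begin{remark}[\textbf{Two messages and perfect secrecy}]
The converse below holds for unlimited interaction and weak secrecy. The achievability scheme has zero error and perfect secrecy, and each party sends one message that does not depend on the other's. Theorem~\ref{thm:main} therefore holds for every source capacity between these extremes. This includes strong and semantic secrecy, and any fixed number of messages greater than one.
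\end{remark}

\begin{remark}[\textbf{Multi-letter upper bounds}]
Theorem~\ref{thm:main} also covers upper bounds that are infima of computable quantities over auxiliary channels with arbitrarily large finite alphabets. An example is $\inf_J\{I(X;Y|J)+I(X,Y;J|Z)\}$ from \cite{GA}. Such a bound still fails if it is applied to $P^{\otimes L}$, divided by $L$, and minimized over all $L$.
\end{remark}

\subsection{Sources that Encode a Gluing Problem}\label{sec:source}

\begin{definition}[\textbf{Tile system}]
A tile system with $s\ge2$ \emph{slots} is a finite set of tile types. All types have the same positive number of \emph{out-ports}, and as many \emph{in-ports}. A \emph{pin} is a pair $(p,\sigma)$ of a port $p$ and a slot $\sigma\in[s]$. The pins of each type are partitioned into \emph{tags} of one or two pins. Each tag has a \emph{window}, which is a nonempty half-open subinterval of $[0,1)$ with rational endpoints.
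\end{definition}

A \emph{collection} $\nu$ is a nonempty finite multiset of types, viewed as disjoint tiles, and $L\nu$ denotes $L$ copies of it. A \emph{gluing} of $\nu$ is a partial matching between its out-ports and its in-ports. Its \emph{density} is the fraction of out-ports that are matched.

For each matched pair $(p,p')$ and each slot $\sigma$, we draw a \emph{link} between the tags containing $(p,\sigma)$ and $(p',\sigma)$. The connected components of the resulting multigraph on tags are paths and cycles, which we call \emph{strands}. A gluing is \emph{proper} if the windows in each strand are pairwise disjoint. It is \emph{light} if the windows in each strand have total length at most $1$.

\begin{lemma}[\textbf{Gluing is undecidable}]\label{lem:tile}
There is an algorithm that maps each Turing machine $\cM$ to a tile system with the following properties. If $\cM$ halts, there are proper gluings of density arbitrarily close to $1$. If $\cM$ does not halt, there is an $\varepsilon\in(0,1]$ such that every light gluing of every collection has density at most $1-\varepsilon$.
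\end{lemma}

Appendix~\ref{app:tile} derives this from \cite{BCLV,BCV}. The next lemma, proved in Appendix~\ref{app:bil}, supplies the correlations.

\begin{lemma}[\textbf{Bilinear correlations}]\label{lem:bil}
Let $k\ge1$, let $m\ge4$ be a multiple of $k$, and put $d=m^3$. One can compute a bilinear map $\beta_k:\F_2^d\times\F_2^d\to\F_2^{km^2}$ with the following property. Let $x=(a,u)$ and $y=(b,v)$ have any joint law under which $u+v=\beta_k(a,b)$ always holds. Then
\[
I(x;y)\ge km^2\Big(\frac{H(a)}d-\PP\big(P_{b|x}(b|x)>2^{-m^2}\big)-\frac{2k+4}m\Big).
\]
The same inequality holds with $(x,a)$ and $(y,b)$ exchanged.
\end{lemma}

Fix a tile system. Let $q$ be a multiple of $6$ that is a common denominator of all window endpoints, and set
\[
k_1=6sq,\qquad k_\sigma=s+1-\sigma\quad(2\le\sigma\le s),\qquad \kappa=\sum_{\sigma=1}^s(k_\sigma+1).
\]
Call $m$ \emph{admissible} if it is a positive multiple of every $k_\sigma$, and put $d=m^3$. Let $\nu$ be a collection with $n$ out-ports. Write $\cP=\cP^+\cup\cP^-$ for its out-ports and in-ports, $\cI=\cP\times[s]$ for its pins, and $\cJ$ for its tags. The rational source $P_{\nu,m}$ is defined as follows. All random choices are uniform and independent.

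\begin{itemize}
\item Alice gets a vector $a_i\in\F_2^d$ for each pin $i$. Bob gets a vector $b_j\in\F_2^d$ for each port or tag $j$.
\item Each pin $i=(p,\sigma)$ has two \emph{couplings}. Its port coupling has partner $p$ and size $k_\sigma$. Its tag coupling has size $1$, and its partner is the tag containing $i$. For a coupling of $i$ with partner $j$ and size $k$, Alice gets a random \emph{share} $u\in\F_2^{km^2}$ and Bob gets the share $v=u+\beta_k(a_i,b_j)$.
\item Pins and ports also have windows. A pin has window $[0,\frac23)$ on an out-port and $[\frac23,1)$ on an in-port. An out-port has window $[0,\frac12)$ and an in-port has window $[\frac12,1)$. From each vector, take the coordinates $l\in\{0,\dots,d-1\}$ with $l/d$ in its window. Let $T$ be the string of all these bits and $t$ its length. We view $T$ as an element of $\F_{2^t}$.
\item Let $A$ denote Alice's vectors and shares, and $B$ Bob's. Choose $\Theta\in\F_{2^t}$ and $\Gamma\in\F_{2^t}\setminus\{0\}$, and set
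\begin{equation}\label{eq:source}
X=(\Theta,A),\qquad Y=(\Theta,B),\qquad Z=(\Gamma,\ \Theta+\Gamma T).
\end{equation}
\end{itemize}

Both $A$ and $B$ are uniform, and Bob's shares are determined by the other variables. Hence $I(A;B)$ is the total length of his shares, which is $2\kappa nm^2$.

\begin{prop}[\textbf{Capacity bounds}]\label{prop:bounds}
If some $L\nu$ has a proper gluing of density $\rho$, then
\begin{equation}\label{eq:lower}
\SK(P_{\nu,m})\ge t+\rho\kappa nm^2 .
\end{equation}
For every $\nu$,
\begin{equation}\label{eq:upper}
\SK(P_{\nu,m})\le2\kappa nm^2+\log3+\sup_{L,\Pi}\frac1L\Big[H(T^L|\Pi)-I(A^L;B^L|\Pi)\Big],
\end{equation}
where $\Pi$ ranges over all random variables jointly distributed with $(A^L,B^L)$.
\end{prop}

\begin{prop}[\textbf{Rigidity}]\label{prop:rigid}
There is a constant $C\ge1$, depending only on the tile system, with the following property. Let $\nu$ be a collection, $m$ admissible and $\eta\in[0,1]$. If some random variable $\Pi$ satisfies
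\begin{equation}\label{eq:near}
H(T|\Pi)-I(A;B|\Pi)\ge t-(\kappa+\eta)nm^2,
\end{equation}
then $\nu$ has a light gluing of density at least $1-C(\eta+m^{-1/2})$.
\end{prop}

These are proved in Sections~\ref{sec:pfbounds} and~\ref{sec:pfrigid}.

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:pfmain}

\subsubsection{\underline{Sources}}
Suppose that, for every rational $P$, the set $\mathcal S$ contains a pair $(P,R)$ with $R\le\SK(P)+\Delta$. Given a machine $\cM$, construct the tile system of Lemma~\ref{lem:tile}, and let $\tau$ be its number of types. While listing $\mathcal S$, search for an integer $N\ge1$ and an admissible $m$ with the following property: for each of the finitely many collections $\nu$ of $N$ tiles, some listed pair $(P_{\nu,m},R)$ has
\begin{equation}\label{eq:stop}
R<t+\Big(1-\frac{2\tau+1}N\Big)\kappa nm^2 .
\end{equation}
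We show that the search succeeds exactly when $\cM$ does not halt. The non-halting machines would then be r.e., a contradiction.

Suppose $\cM$ halts, and fix $N$. Some collection $\nu'$, with $N'$ tiles, has a proper gluing of density at least $1-1/N$. Choose $\nu$ with $N$ tiles in which each type occurs at least $\lfloor Nf\rfloor$ times, where $f$ is its frequency in $\nu'$. Then $N\nu'$ can be turned into $N'\nu$ by replacing at most a fraction $\tau/N$ of its tiles with unglued ones. The gluing stays proper, and its density drops by at most $2\tau/N$. By \eqref{eq:lower}, the right side of \eqref{eq:stop} is at most $\SK(P_{\nu,m})$ for every admissible $m$. So the search never succeeds.

Suppose $\cM$ does not halt. Take $\varepsilon$ from Lemma~\ref{lem:tile}, put $\eta=\varepsilon/(3C)$, and let $m^{-1/2}\le\eta$. The triple $(A^L,B^L,T^L)$ is the triple $(A,B,T)$ of the collection $L\nu$. By Proposition~\ref{prop:rigid}, inequality \eqref{eq:near} fails for this collection and every $\Pi$. Hence \eqref{eq:upper} gives
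\[
\SK(P_{\nu,m})\le t+(\kappa-\eta)nm^2+\log3\qquad\text{for every }\nu .
\]
The search therefore succeeds for any $N$ and $m$ that also satisfy $(2\tau+1)\kappa/N\le\eta/2$ and $\eta m^2/2>\Delta+\log3$.

\subsubsection{\underline{Channels}}
Given a source $P$, identify Alice's alphabet with a cyclic group. On input $\hat x$, let the channel $W_P$ draw $(X,Y,Z)\sim P$ and output $(\hat x+X,Y)$ to Bob and $(\hat x+X,Z)$ to Eve.

With one source letter, the parties can simulate one channel use: Alice announces $\hat x+X$. With one channel use, they can simulate one source letter: Alice sends a uniform $\hat x$ and Bob announces $\hat x+X$. This sum is independent of $(X,Y,Z)$ and lets Alice recover $X$. Thus $\PD(W_P)=\SK(P)$. Since $P\mapsto W_P$ is computable, the claim for channels follows from the claim for sources.

\subsection{Proof of Proposition~\ref{prop:bounds}}\label{sec:pfbounds}

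\subsubsection{\underline{Converse}}
Fix an $L$-letter protocol and drop the superscript $L$. Let $Q=2^t$ and $\Xi=\Theta+\Gamma T$, computed letter by letter. Note that $\Gamma$ is independent of everything Alice and Bob see. We first show that
\begin{equation}\label{eq:hash}
H(\Xi|\Gamma,F)\ge H(\Theta|F)-L\log3 .
\end{equation}
Condition on a value of $F$, and let $(\Theta',T')$ be an independent copy of $(\Theta,T)$. Fix a value $(\theta,\xi)$ of $(\Theta,T)$. If $(\Theta'_l,T'_l)\ne(\theta_l,\xi_l)$, then $\Theta'_l+\Gamma_lT'_l=\theta_l+\Gamma_l\xi_l$ holds for at most one value of $\Gamma_l$. Summing over the set of letters where the two pairs agree gives
\[
\EE_\Gamma\big[P_{\Xi|\Gamma}(\theta+\Gamma\xi\,|\,\Gamma)\big]\le\varphi(\theta):=\sum_{S\subseteq[L]}\PP(\Theta'_S=\theta_S)\,(Q-1)^{-(L-|S|)} .
\]
Moreover, $\sum_\theta\varphi(\theta)=(1+\frac Q{Q-1})^L\le3^L$. Two applications of Jensen's inequality give
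\[
H(\Xi|\Gamma)\ge-\EE\log\varphi(\Theta)\ge H(\Theta)-L\log3,
\]
and averaging over $F$ proves \eqref{eq:hash}.

Put $\Pi=(\Theta,F,\KA)$. Since $H(\Xi|\Gamma,F,\KA)\le H(\Theta|F,\KA)+H(T|\Pi)$, inequality \eqref{eq:hash} implies
\begin{equation}\label{eq:eve}
I(\KA;Z|F)\ge I(\KA;\Theta|F)-H(T|\Pi)-L\log3 .
\end{equation}
Let $\tilde A$ and $\tilde B$ be $A$ and $B$ together with the respective local randomness. Then
\begin{align*}
H(\KA|F)-1-\epsilon\log|\mathcal K|
&\stackrel{(a)}\le I(\KA;\Theta|F)+I(\KA;\tilde B|\Theta,F)\\
&\stackrel{(b)}=I(\KA;\Theta|F)+I(\tilde A;\tilde B|\Theta,F)-I(\tilde A;\tilde B|\Pi)\\
&\stackrel{(c)}\le I(\KA;\Theta|F)+2L\kappa nm^2-I(A;B|\Pi),
\end{align*}
where
\begin{itemize}
\item[(a)] is Fano's inequality;
\item[(b)] holds because $\KA$ is a function of $(\tilde A,\Theta,F)$;
\item[(c)] holds because the identity used in (b), applied to each message in turn, gives $I(\tilde A;\tilde B|\Theta,F)\le I(\tilde A;\tilde B|\Theta)$.
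\end{itemize}
Subtracting \eqref{eq:eve} and using \eqref{eq:ach}, we get
\[
(1-\epsilon)\log|\mathcal K|\le L(2\kappa nm^2+\log3+\epsilon)+1+H(T|\Pi)-I(A;B|\Pi).
\]
This proves \eqref{eq:upper}.

\subsubsection{\underline{Achievability}}
Take $L$ letters of the source and a proper gluing of $L\nu$. For each matched pair $(p,p')$, Alice announces $a_{(p,\sigma)}+a_{(p',\sigma)}$ for all $\sigma$, and Bob announces $b_p+b_{p'}$. Bob also announces $b_j+b_{j'}$ for each link $\{j,j'\}$.

\textbf{Key:} Let $i=(p,\sigma)$ and $i'=(p',\sigma)$ for a matched pair $(p,p')$. Consider their two port couplings, or their two tag couplings, with partners $j,j'$ and shares $(u,v),(u',v')$. By bilinearity,
\begin{equation}\label{eq:merge}
u+u'+\beta_k(a_i,\,b_j+b_{j'})=v+v'+\beta_k(a_i+a_{i'},\,b_{j'}).
\end{equation}
Alice can compute the left side and Bob the right side. The key consists of $\Theta^L$ and all the strings \eqref{eq:merge}. It has $L(t+\rho\kappa nm^2)$ bits.

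\textbf{Security analysis:} The announcements divide the vectors into classes: matched pins, matched ports, strands, and single unmatched pins and ports. Given $F$, the vectors of a class are known translates of one uniform vector, and different classes are independent. The windows within a class are disjoint, so $T^L$ is uniform and independent of $F$. As every $\Gamma_l$ is nonzero, $\Theta^L$ is independent of $(F,Z^L)$.

The strings \eqref{eq:merge} involve disjoint pairs of Alice's shares. They are therefore jointly uniform and independent of $(\Theta^L,F,Z^L)$. So the key is uniform and perfectly secret. Repeating the scheme over blocks proves \eqref{eq:lower}.

\subsection{Proof of Proposition~\ref{prop:rigid}}\label{sec:pfrigid}

Constants in $O(\cdot)$ depend only on the tile system. Put $\delta=\eta+m^{-1/2}$. We write $f\lesssim g$ for $f\le g+O(\delta n)$, and $f\approx g$ when this holds in both directions. Each conclusion below takes a bounded number of steps, so the implied constants stay bounded. Since $H(T|\Pi)\le t$ and mutual information is nonnegative, \eqref{eq:near} gives
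\begin{equation}\label{eq:budget}
I(A;B|\Pi)\le(\kappa+\eta)nm^2,\qquad H(T|\Pi)\ge t-O(nm^2).
\end{equation}

The plan is to study sets of vectors that carry no more entropy than their windows. Such sets of ports turn out to behave like unions of pairs of a matching, and we then show that this matching is nearly light.

\textbf{Random sets:} Work on a finite probability space carrying $(A,B,\Pi)$. Everything up to the end of Step~2 holds on any such space, with the same constants. A \emph{random set} is a subset of $\cI\cup\cP\cup\cJ$ that may depend on the sample point in any way. It has entropy $O(n)$. Let $\|S\|$ be its expected size and $\lambda(S)$ the expected total length of its windows, so that $\lambda(S)\ge\|S\|/q$. Define
\[
h(S)=\tfrac1d\,H\big(S,\ \text{the vectors indexed by }S\ \big|\ \Pi\big).
\]
Then
\begin{equation}\label{eq:poly}
\lambda(S)\lesssim h(S),\qquad h(S)\lesssim h(S\cup D)\lesssim h(S)+\|D\|,\qquad h(S\cup D)+h(S\cap D)\lesssim h(S)+h(D).
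\end{equation}
The first inequality follows from \eqref{eq:budget} and $H(T|\Pi)\le d\,h(S)+t-d\,\lambda(S)$. The others hold exactly once we condition on $(S,D)$, which changes entropies by $O(n)$.

Call $S$ \emph{small} if $\|S\|\lesssim0$, and \emph{tight} if $h(S)\lesssim\lambda(S)$. By \eqref{eq:poly} and the additivity of $\lambda$, the union and the intersection of two tight sets are tight. So is any set that differs from a tight set by a small set.

Let $\mathcal N$ be a deterministic set of indices. Call $D\subseteq\mathcal N$ \emph{closed in $\mathcal N$} if every random $E\subseteq\mathcal N\setminus D$ satisfies
\[
\|E\|\lesssim q\sqrt m\,\max\{h(D\cup E)-h(D),\,0\}.
\]
In particular, such an $E$ is small whenever $h(D\cup E)\le h(D)+O(n/m)$. Tight sets are closed in every $\mathcal N$ containing them, by the first inequality of \eqref{eq:poly}. Also, every random $S\subseteq\mathcal N$ has a \emph{closure}, meaning a set $D\supseteq S$ that is closed in $\mathcal N$ and has $h(D)\lesssim h(S)$. To find one, minimize $h(D)-\|D\|/\sqrt m$ over random sets with $S\subseteq D\subseteq\mathcal N$.

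\textbf{A lower bound on mutual information:} For a set $S$ of pins, let $A_S$ be their vectors together with Alice's shares of their couplings. For a set $D$ of ports and tags, let $B_D$ be their vectors together with Bob's shares of the couplings with partner in $D$. For disjoint random $S_0,S\subseteq\cI$ and disjoint random $D_0,D\subseteq\cP\cup\cJ$, define
\[
\iota(S;D\,|\,S_0,D_0)=\frac1{m^2}\,I(A_S;B_D\,|\,\Upsilon),\qquad \Upsilon=(A_{S_0},B_{D_0},S_0,S,D_0,D,\Pi).
\]
If $D$ is split into disjoint random sets $D_1$ and $D_2$, the chain rule gives
\begin{equation}\label{eq:split}
\iota(S;D\,|\,S_0,D_0)\approx\iota(S;D_1\,|\,S_0,D_0)+\iota(S;D_2\,|\,S_0,D_0\cup D_1),
\end{equation}
and similarly if $S$ is split.

\begin{lemma}\label{lem:cell}
Let $U\subseteq S$ be a random set of pins from one fixed slot. Consider either their port couplings or their tag couplings. Let $k$ be the size of these couplings, and suppose that the set $j(U)$ of partners lies in $D$. Then some random $E\subseteq D$ satisfies
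\begin{equation}\label{eq:cellA}
\iota(S;D\,|\,S_0,D_0)\gtrsim k\big[h(S_0\cup U)-h(S_0)-2\|E\|\big],\qquad h(D_0\cup E)\le h(D_0)+O(n/m).
\end{equation}
For port couplings, some random $E'\subseteq S$ also satisfies
\begin{equation}\label{eq:cellB}
\iota(S;D\,|\,S_0,D_0)\gtrsim k\big[h(D_0\cup j(U))-h(D_0)-\|E'\|\big],\qquad h(S_0\cup E')\le h(S_0)+O(n/m).
\end{equation}
\end{lemma}

\begin{proof}
Let $G$ consist of all shares and a bounded number of random sets, so that $H(G)=O(nm^2)$. If $V$ and $V_0$ are functions of $(A,G)$, then \eqref{eq:budget} gives
\begin{equation}\label{eq:negl}
H(V|V_0,\Pi)-H(V|V_0,\Pi,B,G)\le2H(G)+I(A;B|\Pi)=O(nm^2).
\end{equation}
The same holds with $A$ and $B$ exchanged.

Append $U$ to $\Upsilon$, which changes $\iota$ by $O(n/m^2)$. For $i\in U$, let $x_i=(a_i,u_i)$ and $y_i=(b_{j(i)},v_i)$ be the two sides of its coupling. Fix an order on the pins, and let $x_{<i}$ refer to the earlier pins of $U$. For each value of $\Upsilon$, the chain rule gives
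\[
I(A_S;B_D)\ge\sum_{i\in U}I(x_i;y_i\,|\,x_{<i}).
\]
Let $U'$ be the random set of $i\in U$ for which the realized $b_{j(i)}$ has probability above $2^{-m^2}$ given $(x_{<i},x_i,\Upsilon)$. Apply Lemma~\ref{lem:bil} to each term, conditionally on $(x_{<i},\Upsilon)$, and average. The conditional entropies of the $a_i$ add up to at least $H(a_U|u_U,\Upsilon)$, so
\[
\iota(S;D\,|\,S_0,D_0)\ge k\Big[\tfrac1dH(a_U|u_U,\Upsilon)-\|U'\|\Big]-O(n/m).
\]
By \eqref{eq:negl}, $\frac1dH(a_U|u_U,\Upsilon)\ge h(S_0\cup U)-h(S_0)-O(n/m)$.

Set $E=j(U')$. A partner serves at most two pins of $U$, so $\|U'\|\le2\|E\|$. Given $(A,\Upsilon,U')$, each vector indexed by $E$ lies in a known list of at most $2^{m^2}$ values. These vectors thus have conditional entropy $O(nm^2)$, and \eqref{eq:negl} yields the second part of \eqref{eq:cellA}.

For port couplings, the map $i\mapsto j(i)$ is injective on a slot. Exchanging the two parties then gives \eqref{eq:cellB}.
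\end{proof}

If $D_0$ is closed in a set containing $D$, then $E$ is small and can be dropped from \eqref{eq:cellA}. If $S_0$ is tight, then $E'$ can be dropped from \eqref{eq:cellB}.

\textbf{Step 1: Each family of couplings uses exactly its part of the budget.}
Let $\cI_\sigma=\cP\times\{\sigma\}$, with the corresponding unions $\cI_{<\sigma}$ and $\cI_{\le\sigma}$. Note that $\lambda(\cI_\sigma)=\lambda(\cP)=n$. Put
\[
e_\sigma=h(\cI_{\le\sigma})-\sigma n,\qquad e_0=0,\qquad e=h(\cP)-n .
\]
All of these are $\gtrsim0$ by \eqref{eq:poly}. Define
\[
\iota_\sigma=\iota(\cI_\sigma;\cP\,|\,\cI_{<\sigma},\emptyset),\qquad \iota'_\sigma=\iota(\cI_\sigma;\cJ\,|\,\cI_{<\sigma},\cP).
\]
By the chain rule and \eqref{eq:budget}, $\sum_\sigma(\iota_\sigma+\iota'_\sigma)\lesssim\kappa n$. The empty set is tight, so Lemma~\ref{lem:cell} gives
\begin{equation}\label{eq:three}
\iota_\sigma\gtrsim k_\sigma(n+e_\sigma-e_{\sigma-1}),\qquad \iota_1\gtrsim k_1(n+e),\qquad \iota'_\sigma\gtrsim n+e_\sigma-e_{\sigma-1}-2qe .
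\end{equation}
For the last bound, we used that the set $E\subseteq\cJ$ in \eqref{eq:cellA} satisfies $n+\|E\|/q\lesssim h(\cP\cup E)\lesssim n+e$. Sum these bounds, using the average of the two available for $\iota_1$. The result is
\[
(3sq-k_2)\,e_1+\sum_{\sigma=2}^se_\sigma+e_s+sq\,e\lesssim0 .
\]
Every coefficient is at least $1$. Hence $e\approx0$ and $e_\sigma\approx0$ for all $\sigma$, which means that $\cP$ and all $\cI_{\le\sigma}$ are tight. Returning to \eqref{eq:three} and the bound on the sum, we obtain
\begin{equation}\label{eq:each}
\iota_\sigma\approx k_\sigma n,\qquad \iota'_\sigma\approx n .
\end{equation}

\textbf{Step 2: Tight sets of ports are balanced.}
For a random $D\subseteq\cP$, write $D^c=\cP\setminus D$ and
\[
h_\sigma(D)=h\big(\cI_{<\sigma}\cup(D\times\{\sigma\})\big)-h(\cI_{<\sigma}),\qquad \alpha(D)=\tfrac23\|D\cap\cP^+\|+\tfrac13\|D\cap\cP^-\| .
\]
Since $\cI_{<\sigma}$ is tight, $h_\sigma(D)\gtrsim\alpha(D)$. We claim that
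\begin{equation}\label{eq:crit}
h_\sigma(D)+h_\sigma(D^c)\lesssim n\quad\Longrightarrow\quad D\text{ and }D^c\text{ are tight.}
\end{equation}
Indeed, $\alpha(D)+\alpha(D^c)=n$, so the hypothesis makes $\cI_{<\sigma}\cup(D\times\{\sigma\})$ tight. In $\iota_\sigma$, split $\cI_\sigma$ into $D\times\{\sigma\}$ followed by $D^c\times\{\sigma\}$, and apply \eqref{eq:cellB} to both terms. With \eqref{eq:each}, this gives $h(D)+h(D^c)\lesssim n=\lambda(D)+\lambda(D^c)$, which proves \eqref{eq:crit}.

Now let $D$ be closed in $\cP$. In $\iota_1$, split $\cP$ into $D$ followed by $D^c$. Both \eqref{eq:cellA} and \eqref{eq:cellB} apply to the first term, and \eqref{eq:cellA} applies to the second. Thus
\[
\max\{h_1(D),h(D)\}+h_1(D^c)\lesssim n .
\]
By \eqref{eq:crit}, $D$ and $D^c$ are tight. Also $\lambda(D)\lesssim h(D)\lesssim n-\alpha(D^c)=\alpha(D)$. The set $D^c$ is tight, hence closed, so likewise $\lambda(D^c)\lesssim\alpha(D^c)$. Therefore $\lambda(D)\approx\alpha(D)$. As $\lambda(D)=\frac12\|D\|$, this says that $D$ is \emph{balanced}:
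\[
\|D\cap\cP^+\|\approx\|D\cap\cP^-\|\approx\lambda(D).
\]
We have the following three facts.
\begin{enumerate}
\item[(F1)] Tight sets of ports are balanced. Their complements, unions, intersections and symmetric differences are tight.
\item[(F2)] If two tight sets of ports agree on $\cP^+$ up to a small set, then they agree on $\cP$ up to a small set. This follows by applying (F1) to their symmetric difference.
\item[(F3)] If $D$ is a closure in $\cP$ of $S\subseteq\cP^+$, then $D$ is tight and $(D\cap\cP^+)\setminus S$ is small. This holds because $\|D\cap\cP^+\|\approx\lambda(D)\lesssim h(D)\lesssim\|S\|$.
\end{enumerate}

\textbf{Step 3: Extracting a matching.}
Let $\omega=(A,B,\Pi)$. For each deterministic $S\subseteq\cP^+$, choose a closure $D_S=D_S(\omega)$ in $\cP$ on the probability space of $\omega$. Now enlarge the space by three uniformly random subsets $R_1,R_2,R_3$ of $\cP^+$, independent of each other and of $\omega$.

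Suppose that $R\subseteq\cP^+$ is uniform and independent of $\omega$. Averaging (F3) over the values of $R$ shows that $D_R$ is tight and agrees with $R$ on $\cP^+$ up to a small set. Here, removing the conditioning on $R$ costs at most $n$ bits. By (F1) and (F2), $D_{R_1}\triangle D_{R_2}$ and $D_{R_1\triangle R_2}$ differ by a small set.

For $p'\in\cP^-$, let $f_{\omega,p'}(S)\in\F_2$ indicate whether $p'\in D_S(\omega)$. We have just shown that
\[
\EE_\omega\sum_{p'\in\cP^-}\PP\big(f_{\omega,p'}(R_1)+f_{\omega,p'}(R_2)\ne f_{\omega,p'}(R_1\triangle R_2)\ \big|\ \omega\big)\lesssim0 .
\]
A Boolean function $f$ that fails this test with probability $\zeta$ differs from some parity function on at most a fraction $\zeta$ of its inputs \cite{BLR,BCHKS}. (The cubes of the Fourier coefficients of $(-1)^f$ sum to $1-2\zeta$ and their squares sum to $1$, so some coefficient is at least $1-2\zeta$.) Let $N_{p'}=N_{p'}(\omega)\subseteq\cP^+$ be the support of such a parity for $f_{\omega,p'}$, and define
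\[
\Lambda(S)=S\cup\{p'\in\cP^-:\ |N_{p'}\cap S|\text{ is odd}\},\qquad S\subseteq\cP^+ .
\]
If $R$ is uniform and independent of $\omega$, then $\Lambda(R)$ differs from $D_R$ by a small set, so it is tight. Now let $S\subseteq\cP^+$ be any function of $(\omega,R_1,R_2)$. Each of $R_3$ and $S\triangle R_3$ is uniform and independent of $\omega$. Hence
\[
\Lambda(S)=\Lambda(S\triangle R_3)\,\triangle\,\Lambda(R_3)\quad\text{is tight.}
\]

By (F2), $\Lambda(R_1)\cap\Lambda(R_2)$ and $\Lambda(R_1\cap R_2)$ differ by a small set. They differ at $p'$ exactly when
\[
\sum_{p_1\ne p_2\in N_{p'}}\mathbf 1\{p_1\in R_1\}\,\mathbf 1\{p_2\in R_2\}
\]
is odd. If $|N_{p'}|\ge2$, this is a nonzero bilinear form over $\F_2$, and it is odd with probability at least $\frac14$. So the set of $p'$ with $|N_{p'}|\ge2$ is small.

Let $S^*$ be the set of $p\in\cP^+$ for which no $N_{p'}$ equals $\{p\}$. Every in-port $p'\in\Lambda(S^*)$ has $|N_{p'}|\ge2$, and $\Lambda(S^*)$ is balanced. So $S^*$ is small. Match each $p\in\cP^+\setminus S^*$ with one $p'$ such that $N_{p'}=\{p\}$. This defines a gluing $M=M(\omega)$ of expected density $1-O(\delta)$.

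Finally, let $D\subseteq\cP$ be tight and a function of $\omega$. By (F2), it differs from $\Lambda(D\cap\cP^+)$ by a small set. This gives a fourth fact.
\begin{enumerate}
\item[(F4)] The expected number of pairs of $M$ with exactly one port in $D$ is $O(\delta n)$.
\end{enumerate}

\textbf{Step 4: Almost all strands are light.}
Return to the probability space of $\omega$. Call a strand of $M$ \emph{heavy} if its windows have total length above $1$. Walk along a spanning path of each heavy strand, and cut off a \emph{segment} each time the accumulated length exceeds $1$. Each segment has length at least $1+1/q$ and at most $q+1$ tags. At most $q$ tags of the strand are left over.

Let $S$ contain one tag from each segment. The heavy strands then have at most $(2q+1)\|S\|$ tags in expectation. Let $\cP\cup D$, with $D\subseteq\cJ$, be a closure of $\cP\cup S$ in $\cP\cup\cJ$. Since $\cP$ is tight,
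\begin{equation}\label{eq:DS}
n+\lambda(D)\lesssim h(\cP\cup D)\lesssim h(\cP\cup S)\lesssim n+\|S\| .
\end{equation}
Let $U_\sigma$ be the set of ports $p$ for which the tag containing $(p,\sigma)$ is in $D$. In $\iota'_\sigma$, split $\cJ$ into $D$ followed by $\cJ\setminus D$. Both $\cP$ and $\cP\cup D$ are closed in $\cP\cup\cJ$, so \eqref{eq:cellA} and \eqref{eq:each} give
\[
h_\sigma(U_\sigma)+h_\sigma(U_\sigma^c)\lesssim n .
\]
By \eqref{eq:crit}, each $U_\sigma$ is tight. By (F4), the expected number of links between $D$ and $\cJ\setminus D$ is $O(\delta n)$.

Every segment meets $D$, so it either lies in $D$ or contains such a link. Hence $(1+1/q)\|S\|\lesssim\lambda(D)$. Comparing with \eqref{eq:DS} shows that $S$ is small.

Delete from $M$ every pair that creates a link in a heavy strand. This removes $O(\delta n)$ pairs in expectation. The heavy strands fall apart into single tags and the other strands can only split, so the new gluing is light. For some $\omega$, its density is $1-O(\delta)$. This proves Proposition~\ref{prop:rigid}.

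\subsection{Proof of Corollary~\ref{cor:main}}

We may take $\Delta$ to be an integer. If an algorithm outputs a rational $r(P)$ within $\Delta$ of $\SK(P)$, then the pairs $(P,r(P)+\Delta)$ contradict Theorem~\ref{thm:main} with gap $2\Delta$. This proves the first claim.

Entropy has a computable modulus of continuity, so a grid search evaluates any finite-letter formula to within one bit. The second claim therefore follows from the first.

For the third claim, let $\mathcal S$ be the set of pairs $(P,R)$ for which $\SK(P)\le R$ is provable. Apply Theorem~\ref{thm:main} with gap $\Delta+1$, and choose a rational $R$ between $\SK(P)+\Delta$ and $\SK(P)+\Delta+1$. The arguments for $\PD$ are identical.

\section{Concluding Remarks}\label{sec:end}

The problem of Maurer and of Ahlswede and Csisz\'ar has no solution of the usual kind. With finite alphabets, no memory and only two legitimate parties, the secrecy capacity with public discussion cannot be computed. A cost constraint raises the number of auxiliaries for the WTC from one to two \cite{SBGPS}, whereas a public message in each direction leaves no finite number that works. The reason is that a good protocol must decide which letters to combine with which, and these decisions can encode an arbitrary finite graph.

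The alphabets in our construction are very large and grow with the Turing machine. The theorem therefore says nothing about a fixed alphabet size, and exact formulas for binary or Gaussian sources remain possible. Our sources also have large capacity. Whether $\SK(P)>0$ is decidable, and whether $\SK$ can be approximated within a constant factor, are not settled here.

\appendices

\section{Proof of Lemma~\ref{lem:tile}}\label{app:tile}

We use the following result. It is the second main theorem of \cite{BCLV}, which turns tailored games into subgroup tests, combined with \cite[Theorem~1.1]{BCV}.

\begin{theorem}[\cite{BCLV,BCV}]\label{thm:AL}
There is an algorithm that maps each Turing machine $\cM$ to a finite set $\Sigma$ of generators, a finite set $\mathcal W$ of words in the free group on $\Sigma$, and a family $\mathcal A$ of subsets of $\mathcal W$, with the following property. Given an action of the free group on a nonempty finite set, say that a point $x$ \emph{passes} if $\{w\in\mathcal W:wx=x\}\in\mathcal A$. The supremum, over all such actions, of the fraction of passing points equals $1$ if and only if $\cM$ halts.
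\end{theorem}

In \cite{BCLV}, a test is a probability distribution on finitely many conditions of this form, and the supremum of its acceptance probability is called the sofic value. We have taken the conjunction of the conditions of positive probability, which does not affect whether the supremum is $1$. We may assume that $\Sigma$ is nonempty and that $\mathcal W$ does not contain the empty word.

\textbf{Tile types:} Write each $w\in\mathcal W$ as $g_\ell\cdots g_1$, where $\ell=\ell(w)$ and each $g_j$ is a generator or its inverse. The pairs $(w,j)$ with $j\in[\ell]$ are called \emph{steps}. A type is a function $\mu$ that assigns a \emph{message} $\mu(w,j)\in\{*,1,2,3\}$ to each $w$ and each $0\le j\le\ell$, subject to two conditions:
\begin{enumerate}
\item $\{w:\mu(w,0)=*\}\in\mathcal A$;
\item for each $w$, the messages $\mu(w,0)$ and $\mu(w,\ell)$ are either both $*$ or two different numbers.
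\end{enumerate}
Each type has one out-port and one in-port for every $g\in\Sigma$. If $g_j=g$, the \emph{exit} of step $(w,j)$ is the out-port of $g$ and its \emph{entry} is the in-port of $g$. If $g_j=g^{-1}$, the two are exchanged. The exit shows the message $\mu(w,j-1)$ and the entry shows $\mu(w,j)$. The \emph{color} of a port consists of its generator and the message it shows for each step using that generator. Number the colors $1,\dots,c$.

\textbf{Tags:} There are two color slots, and one further slot for each step.

In the color slots, every pin is a tag by itself. In the first, a port of color $i$ has window $[0,\frac i{c+1})$ if it is an out-port and $[\frac i{c+1},1)$ if it is an in-port. The second is the same with $c+1-i$ in place of $i$.

In the slot of a step, its entry and exit give an \emph{entry pin} and an \emph{exit pin}. For each step with $\mu(w,j)=*$, there is a tag named $(w,j)$ with window $[\frac{j-1}\ell,\frac j\ell)$. It consists of the entry pin of step $(w,j)$ and the exit pin of step $(w,j+1)$, where $(w,\ell+1)$ means $(w,1)$. Every remaining pin is a tag by itself, with window $[0,\frac12)$ on an out-port and $[\frac12,1)$ on an in-port. By condition 2, an entry or exit pin belongs to a two-pin tag exactly when its port shows $*$ for that step.

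\textbf{From actions to proper gluings:} Suppose all but a fraction $\varepsilon<1$ of the points pass. For each $w$, let $\chi_w(x)=*$ if $wx=x$. On the other points, choose $\chi_w(x)\in\{1,2,3\}$ with $\chi_w(wx)\ne\chi_w(x)$, which is possible because cycles are $3$-colorable.

Give each passing point $x$ a tile of type $\mu_x(w,j)=\chi_w((g_j\cdots g_1)^{-1}x)$. Both conditions hold. Whenever $x$ and $gx$ pass, match the out-port $g$ of $x$ with the in-port $g$ of $gx$. The density is at least $1-\varepsilon/(1-\varepsilon)$.

Matched ports have equal colors. So a one-pin tag is linked, if at all, to a one-pin tag with the complementary window. Every other strand is contained in the set of tags $(w,j)$ at the points $g_j\cdots g_1x$, $j\in[\ell]$, for some $w$ and some fixed point $x$ of $w$. These windows are disjoint. Thus the gluing is proper.

\textbf{From light gluings to actions:} Suppose a light gluing has density $1-\varepsilon$. If an out-port of color $i$ is matched with an in-port of color $i'$, the first color slot forces $i\le i'$ and the second forces $i\ge i'$. So matched ports have equal colors, and each generator defines a partial injection on the tiles. Extend these to permutations.

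Call a tile $x$ \emph{good} if, for every $w$, the path $x,\,g_1x,\,\dots,\,wx$ uses only matched pairs. For a given step, different starting tiles use different edges. Hence all but a fraction $s|\Sigma|\varepsilon$ of the tiles are good.

Let $x$ be good. Equality of colors carries its message along the path, so $\mu_{g_j\cdots g_1x}(w,j)=\mu_x(w,0)$ for all $j$. There are two cases.
\begin{itemize}
\item If $\mu_x(w,0)$ is a number, then $\mu_{wx}(w,\ell)=\mu_x(w,0)\ne\mu_x(w,\ell)$. So $wx\ne x$.
\item If $\mu_x(w,0)=*$, then the tag $(w,\ell)$ at $x$ and the tags $(w,j)$ at $g_j\cdots g_1x$, $j\in[\ell]$, lie in one strand. Each has length $1/\ell$, so by lightness these $\ell+1$ tags are not all distinct. Only the first and last can coincide, so $wx=x$.
\end{itemize}
By condition 1, $x$ passes. If $\cM$ does not halt, Theorem~\ref{thm:AL} therefore bounds $\varepsilon$ away from zero. This proves Lemma~\ref{lem:tile}.

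\section{Proof of Lemma~\ref{lem:bil}}\label{app:bil}

Put $r=m/k+1$ and $r'=2m^2$. We choose $\beta_k$ so that it does not vanish on the product of any two subspaces of dimensions $r$ and $r'$, in either order. There are at most $2\cdot2^{d(r+r')}$ such products. A uniformly random bilinear map vanishes on a given one with probability $2^{-km^2rr'}$. Since
\[
km^2rr'-d(r+r')=2km^4-dr\ge m^4-m^3>1,
\]
a suitable map exists, and exhaustive search finds one. The property is symmetric, so it suffices to prove the displayed inequality of the lemma.

Let $\mathcal E$ be the event that $P_{b|x}(b|x)\le2^{-m^2}$, and put $\theta=1-\PP(\mathcal E)$. Let $\mathcal G$ be the event that $\mathcal E$ occurs and $\PP(\mathcal E|x)\ge1/m$. Then $\PP(\mathcal G)\ge1-\theta-1/m$. If $\PP(\mathcal G)=0$, the claimed bound is negative and there is nothing to prove.

Otherwise, work under the law conditioned on $\mathcal G$. Given $x$, every value of $b$ now has probability at most $m2^{-m^2}$. Draw $y_l=(b_l,v_l)$, $l=0,\dots,r$, independently from the law of $y$ given $x$. The affine span of $b_0,\dots,b_{l-1}$ has at most $2^{l-1}$ points. So $b_0,\dots,b_r$ are affinely dependent with probability at most $2^rm2^{-m^2}\le1/d$.

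In all cases, $a$ satisfies
\[
\beta_k(a,\,b_l+b_0)=v_l+v_0,\qquad l\in[r].
\]
If the $b_l$ are affinely independent, the solutions of this system form an affine space of dimension less than $r'$, by the choice of $\beta_k$. Thus $H(a|y_0,\dots,y_r,\mathcal G)\le r'+1$. Conditional independence of the $y_l$ gives
\[
(r+1)\,I(x;y|\mathcal G)\ge I(x;y_0,\dots,y_r|\mathcal G)\ge H(a|\mathcal G)-r'-1 .
\]

The indicator of $\mathcal G$ has entropy at most $1$. Hence
\[
I(x;y)\ge\PP(\mathcal G)\,I(x;y|\mathcal G)-1,\qquad \PP(\mathcal G)\,H(a|\mathcal G)\ge H(a)-1-(\theta+1/m)\,d .
\]
Combining these inequalities, and using $H(a)\le d$ and $m\ge4$, we obtain
\[
I(x;y)\ge\frac{H(a)-\theta d-3m^2-2}{m/k+2}-1\ge km^2\Big(\frac{H(a)}d-\theta-\frac{2k+4}m\Big).
\]

\end{document}
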